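\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}\def\P{\mathbb P}
\def\T{\mathcal T}\def\K{\mathcal K}\def\eps{\varepsilon}
\def\br{\mathbf r}\def\bc{\mathbf c}\def\mm{\mathsf m}\def\hX{\widehat X}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Given margins and random optimal transport]{Large random matrices with given margins are random optimal transport plans}
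\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a large matrix with i.i.d.\ entries, conditioned on its row and column sums, is within total variation distance $o(1)$ of the optimal plan of an explicit transportation problem with independent random convex costs. The transference principle of Lyu and Mukherjee applies to superexponentially rare events. This \emph{lossless transference principle} gives the probability of every event. It holds for a broad class of lattice and continuous base measures, not necessarily log-concave, and for all tame margins of bounded aspect ratio. In the lattice case the margins may be sparse, down to polylogarithmic line sums. The proof starts from an exact formula, valid without tameness, for the joint law of the optimal plan and its Kantorovich potentials.

As applications, we sandwich the conditioned matrix entrywise between two nearly equal matrices with independent entries. In the same generality, we settle the conjectures of Lyu and Mukherjee on the largest entry and on the singular value distribution.
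\end{abstract}

\maketitle

\section{Introduction and main results}

Fix a measure $\mu$ on $\R$, and let $X$ be an $m\times n$ matrix drawn from $\mu^{\otimes(m\times n)}$ and conditioned to have row sums $\br$ and column sums $\bc$. Uniform contingency tables, uniform bipartite graphs with given degrees, and uniform points of transportation polytopes are all of this form.

Lyu and Mukherjee \cite{LM}, building on work of Barvinok \cite{Bar}, asked what $X$ looks like. They compared it with a matrix $Y$ whose entries are independent exponential tilts of $\mu$. For $m\asymp n$ their comparison loses a factor $\exp(n^{3/2+o(1)})$ in general, and $\exp(O(n\log n))$ for the counting and Lebesgue measures \cite[Thms.\ 1.13, 1.14]{LM}. A large loss is unavoidable, because $Y$ almost never has the right margins. An event of probability $1/2$, or even $e^{-n}$, is therefore beyond the reach of this comparison. We consider the following question:
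\[
\textit{Is there a simple function of independent variables with nearly the same law as $X$?}
\]
The answer is yes:
\[
\begin{array}{ll}
\textbf{Lossless transference:}&\textit{Give each cell a suitable independent random convex cost.}\\
&\textit{Then $X$ is asymptotically the cheapest table with margins $(\br,\bc)$.}
\end{array}
\]
For instance, a uniform contingency table with tame margins is asymptotically the maximizer of
\begin{equation}\label{eq:harm}
\sum_{i,j}\Big[E_{ij}\Big(1+\frac12+\dots+\frac1{x_{ij}}\Big)-h_{ij}z_{ij}x_{ij}\Big].
\end{equation}
Here the $E_{ij}$ are i.i.d.\ standard exponentials, and the $h_{ij}z_{ij}$ are explicit numbers of order $1/n$.

\subsection{Base measures and tame margins}

We treat two kinds of \emph{base measure} together, and distinguish them by a parameter $\iota$.
\begin{itemize}[leftmargin=2em]
\item \emph{Lattice case} ($\iota=1$): $\mu$ has a mass function $p$ with $\{p>0\}=\Z\cap[A,B]$, where $A=0$ and $B\in\{1,2,\dots,\infty\}$.
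\item \emph{Continuous case} ($\iota=0$): $\mu$ has a density $p$ that is positive and continuous on a possibly infinite interval $(A,B)$, and zero elsewhere.
\end{itemize}
We require that $\psi(\theta):=\log\int e^{\theta x}\mu(dx)$ be finite exactly on a nonempty open interval $\Theta$. Let $\mu_\theta$ be the probability measure with density $p_\theta(x)=e^{\theta x-\psi(\theta)}p(x)$, and let $F_\theta$ be its distribution function. Its \emph{Stein kernel} is defined on $\{p>0\}$ by
\begin{equation}\label{eq:stein}
\tau_\theta(x):=-\frac{\partial_\theta F_\theta(x)}{p_\theta(x)}
=\frac1{p_\theta(x)}\iint_{y\le x<y'}(y'-y)\,\mu_\theta(dy)\,\mu_\theta(dy').
\end{equation}
The mean of $\tau_\theta$ under $\mu_\theta$ is the variance $\psi''(\theta)$.

\begin{assumption}\label{ass}
For $\theta$ in any compact subset of $\Theta$, and with $C$ depending on that subset,
\[
p_\theta(x)\le C,\qquad \tau_\theta(x)\le C(1+|x|),\qquad |\tau_\theta(x)-\tau_\theta(y)|\le C|x-y|(1+|x|+|y|)^C .
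\]
\end{assumption}

In the lattice case only the middle bound is a restriction. It holds if $B<\infty$, or if $p$ is within constant factors of a log-concave sequence. Continuous examples are the Gaussian and Laplace laws, Lebesgue measure on $(0,\infty)$, Gamma laws of shape at least one, and all positive $C^1$ densities on a compact interval.

Throughout, $m,n\ge2$, and some real matrix with entries in $(A,B)$ has margins $(\br,\bc)$. In the lattice case the margins are integers. Let $\T$ be the set of matrices with these margins and entries in $\{p>0\}$. We write $dx$ for counting measure on $\T$, or for Lebesgue measure in the upper left $(m-1)\times(n-1)$ entries. The law of $X$ is
\[
\lambda(dx)\propto\prod_{e}p(x_e)\,dx .
\]
We view rows and columns as the $N=m+n$ vertices $v$ of the complete bipartite graph, and cells $e=(i,j)$ as its edges.

As in \cite{LM}, the \emph{typical table} $Z=(z_e)$ is the matrix with margins $(\br,\bc)$ of the form $z_e=\psi'(\theta_e)$, $\theta_e=\alpha^*_i+\beta^*_j$. For every $x\in\T$, the potentials $(\alpha^*,\beta^*)$ maximize the likelihood $\prod_e p_{\alpha_i+\beta_j}(x_e)$. The comparison matrix $Y$ has independent entries $Y_e\sim\mu_{\theta_e}$.

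\begin{definition}[Tame margins]
Let $\rho\in(0,1]$ in the lattice case and $\rho=1$ in the continuous case. The margins are \emph{$\delta$-tame at density $\rho$} if $\delta\le m/n\le1/\delta$ and
\[
\max(A+\delta,-1/\delta)\le z_e/\rho\le\min(B-\delta,1/\delta)\qquad\text{for all }e.
\]
We write $d:=\rho n$.
\end{definition}

For $\rho=1$ this is the tameness of \cite{LM} with a bounded aspect ratio. Small $\rho$ allows sparse margins, with line sums of order $d$ (see Example \ref{ex:sparse}).

\subsection{The random transport model and its exact law}

Give each cell a base measure $\nu_e$ with the same support as $\mu$ and with a tilt interval containing $\Theta$. Denote the density, distribution function, mean and Stein kernel of its tilts by $p_{e,\theta}$, $F_{e,\theta}$, $\mm_{e,\theta}$ and $\tau_{e,\theta}$.

\begin{definition}[Random transport model]\label{def:model}
Let $U_e$ be i.i.d.\ uniform on $(0,1)$. For $x<B$ with $p(x)>0$, let $T_e(x)$ be the solution $\theta$ of $F_{e,\theta}(x)=U_e$. Let $C_e(x)=\sum_{0\le k<x}T_e(k)$ in the lattice case, and let $C_e$ be a primitive of $T_e$ in the continuous case. The \emph{random optimal plan} is
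\[
\hX:=\operatorname*{arg\,min}_{x\in\T}\ \sum_eC_e(x_e).
\]
\end{definition}

Given $x\in\T$ and potentials $(\alpha,\beta)$, put $\vartheta_e=\alpha_i+\beta_j$ and weight the two orientations of $e=(i,j)$ by
\begin{equation}\label{eq:weights}
w(i\to j)=\tau_{e,\vartheta_e}(x_e),\qquad w(j\to i)=\tau_{e,\vartheta_e}(x_e)+\iota\,(x_e-\mm_{e,\vartheta_e}).
\end{equation}
Let $D_o$ be the sum, over spanning trees directed towards the vertex $o$, of the product of the arc weights. Potentials are taken modulo $(\alpha,\beta)\sim(\alpha+t,\beta-t)$. They carry the Lebesgue measure obtained by pinning any one coordinate.

\begin{theorem}[Exact law]\label{thm:exact}
The plan $\hX$ exists and is unique almost surely. For each vertex $o$ one can choose Kantorovich potentials $(\widehat\alpha,\widehat\beta)$, satisfying
\begin{equation}\label{eq:kkt}
F_{e,\widehat\alpha_i+\widehat\beta_j}(\hX_e-)\le U_e\le F_{e,\widehat\alpha_i+\widehat\beta_j}(\hX_e)\qquad\text{for all }e=(i,j),
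\end{equation}
so that $(\hX,\widehat\alpha,\widehat\beta)$ has joint density
\begin{equation}\label{eq:exact}
D_o(x,\alpha,\beta)\prod_e p_{e,\alpha_i+\beta_j}(x_e)
\end{equation}
on the set where all these tilts are defined.
\end{theorem}

This theorem needs neither tameness nor Assumption \ref{ass}. We will use it with $D_o$ in the following form. Let $\Delta_v$ be the total weight of the arcs leaving $v$, and let $M$ be the two-step transition matrix on columns. For a column $o$, the directed matrix-tree theorem and a Schur complement give
\begin{equation}\label{eq:schur}
D_o=\det(I-M^{(o)})\prod_{v\ne o}\Delta_v,\qquad M_{jk}=\sum_i\frac{w(j\to i)\,w(i\to k)}{\Delta_j\Delta_i},
\end{equation}
where $M^{(o)}$ is $M$ with row and column $o$ deleted.

\subsection{Lossless transference}

Suppose $\nu_e=\mu$ for all $e$. Then the product in \eqref{eq:exact} is the density of $\lambda$ times a function of the potentials, so only $D_o$ separates $\hX$ from $X$. To first order, $\log D_o$ is a sum of functions of single entries, and a small change of base measure cancels this sum. Put
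\[
\tau_e:=\tau_{\theta_e},\qquad \sigma_e^2:=\psi''(\theta_e),\qquad V_v:=\sum_{e\ni v}\sigma_e^2,\qquad h_{ij}:=\frac1{V_i}+\frac1{V_j},
\]
and define the \emph{corrected base measures}
\begin{equation}\label{eq:nu}
\nu_e(dx):=e^{-\kappa_e(x)}\mu(dx),\qquad \kappa_e(x):=\min\{h_e\tau_e(x),\ (\log n)^2/n\}.
\end{equation}
If the Stein kernels of $\mu$ are affine in $x$, we also allow the choice $\kappa_e=h_e\tau_e$ for all $e$. We call this the \emph{affine choice}.

\begin{theorem}[Lossless transference]\label{thm:main}
Let $\mu$ satisfy Assumption \ref{ass}, and let $(\br,\bc)$ be $\delta$-tame at density $\rho$. Let $X\sim\lambda$, and let $\hX$ be the random optimal plan for the corrected base measures. Then, for some $C=C(\mu,\delta)$,
\[
d_{TV}(X,\hX)\le\epsilon_n:=C(\log n)^C\,d^{-1/4}.
\]
\end{theorem}

For the dense margins of \cite{LM} the error is $n^{-1/4+o(1)}$. It tends to zero as soon as the line sums exceed a fixed power of $\log n$. This also gives a structure theorem for sparse margins, a regime raised as an open direction in \cite[Sec.\ 10]{LM}.

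\subsection{Applications}

We keep the hypotheses of Theorem \ref{thm:main}, and allow the constant in $\epsilon_n$ to increase. Let $Y_e(t)$ be the $U_e$-quantile of $\mu_{\theta_e+t}$. The matrix $Y(t)$ has independent entries and increases with $t$, and we realize $Y$ as $Y(0)$. Put $\eta:=(\log n)^2/\sqrt d$, and assume that $\epsilon_n<1$.

\begin{corollary}[Sandwich]\label{cor:sand}
There is a coupling in which, with probability at least $1-\epsilon_n$,
\[
Y_e(-3\eta)\le X_e\le Y_e(3\eta)\qquad\text{for every cell }e.
\]
\end{corollary}

\begin{corollary}[Largest entry]\label{cor:max}
We have $\sup_s|\P(\max_eX_e\le s)-\P(\max_eY_e\le s)|\le\epsilon_n$. In particular, $\max_eX_e=O(\log n)$ with probability at least $1-2\epsilon_n$.
\end{corollary}

\begin{corollary}[Singular values]\label{cor:esd}
In the coupling of Corollary \ref{cor:sand}, with probability at least $1-\epsilon_n$, the empirical singular value distributions of $(X-Z)/\sqrt d$ and $(Y-Z)/\sqrt d$ are within $2$-Wasserstein distance $\epsilon_n$.
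\end{corollary}

The last two corollaries prove Conjectures 2.1 and 2.2 of \cite{LM} for exact conditioning, bounded aspect ratio, and base measures satisfying Assumption \ref{ass}.

\subsection{Organization of the paper}

Section \ref{sec:back} discusses earlier work and Section \ref{sec:ex} gives examples. Theorem \ref{thm:exact} is proved in Section \ref{sec:exact}, Theorem \ref{thm:main} in Section \ref{sec:main}, and the corollaries in Section \ref{sec:app}. Section \ref{sec:end} lists what remains open.

\section{Background, Discussions, and Conjectures}\label{sec:back}

\subsection{Random matrices with given margins}

Comparison with a maximum entropy product measure goes back to Barvinok \cite{Bar} and to Chatterjee, Diaconis and Sly \cite{CDS}. For the classical base measures, asymptotic enumeration \cite{BH,IM} gives finer information, such as the probabilities of small patterns. Duan, Lyu and Powell have studied Sinkhorn rescalings of independent matrices \cite{DLP1}. They have also obtained fluctuation results for conditioned Poisson matrices from an exact coupling with Gibbs permutations \cite{DLP2}, which is special to Poisson weights. We know of no earlier description of the whole matrix in total variation for a general base measure.

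Polynomial-time sampling is now known for contingency tables with arbitrary margins \cite{OAI}, and the swap chain on binary tables is known to mix rapidly \cite{FQW}. Theorem \ref{thm:main} is a structural statement of a different kind. On tame margins, it produces a nearly exact sample from a single convex-cost flow computation.

\subsection{Sampling by solving for the parameter}

By \eqref{eq:kkt}, $\hX$ is obtained by freezing the noise $U$ and moving the tilt until the margins are right. Engen and Lilleg{\aa}rd \cite{EL} proposed this device for conditioning on a sufficient statistic. Lindqvist and Taraldsen \cite{LT} found the weights that are needed in general, and the continuous case of \eqref{eq:exact} is a formula of that type. Sampling by optimizing a randomly perturbed energy is also known as perturb-and-MAP \cite{PY}.

For Bernoulli variables with a single sum constraint, our model is Ros\'en's Pareto sampling \cite{Ros}. Bondesson, Traat and Lundqvist \cite{BTL} adjusted its parameters to approach the conditioned law, and \eqref{eq:nu} is the analogue of their adjustment. The difficulty here is that there are $m+n-1$ constraints, so the weight $D_o$ is a determinant of growing order.

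In the lattice case the Kantorovich potentials are not unique. We select them by a rooted shortest-path tree, which leads to a directed matrix-tree factor. Mordant \cite{Mor} used this selection for the random assignment problem, and we borrow the idea from there.

\subsection{Sandwich theorems}

Kim and Vu \cite{KV} conjectured that a random regular graph of degree $\gg\log n$ lies between two nearly equal binomial random graphs. After work of Gao, Isaev and McKay \cite{GIM}, this was proved by Behague, Il'kovi\v c and Montgomery \cite{BIM}. Biregular graphs are treated in \cite{KRRS}. Corollary \ref{cor:sand} requires a larger power of $\log n$, but it covers irregular margins and general base measures.

Our proof needs $d$ to be large so that the potentials concentrate. We do not expect the conclusion to need this.

\begin{conjecture}
In the lattice case of Theorem \ref{thm:main}, $d_{TV}(X,\hX)\to0$ as $n\to\infty$, uniformly over all densities, including bounded line sums.
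\end{conjecture}

\section{Examples}\label{sec:ex}

\begin{example}[Bernoulli base measure]
Here $\tau_e(x)=z_e(1-x)$ and $\sigma_e^2=z_e(1-z_e)$. With the affine choice, $\hX$ maximizes $\sum_e(G_e+h_ez_e)x_e$, where the $G_e=\log(U_e/(1-U_e))$ are i.i.d.\ logistic. So the heaviest bipartite graph with given tame degrees, for these edge weights, is asymptotically uniform.
\end{example}

\begin{example}[Counting and Lebesgue base measures]
Let $E_e=-\log(1-U_e)$ and make the affine choice. For counting measure on $\Z_{\ge0}$ we have $\tau_e(x)=z_e(x+1)$, $\sigma_e^2=z_e(1+z_e)$ and $T_e(k)=h_ez_e-E_e/(k+1)$. This gives \eqref{eq:harm}. For Lebesgue measure on $(0,\infty)$ we have $\tau_e(x)=z_ex$ and $\sigma_e^2=z_e^2$. So a uniform point of a tame transportation polytope is asymptotically the maximizer of $\sum_e(E_e\log x_e-h_ez_ex_e)$.
\end{example}

\begin{example}[Gaussian and Poisson base measures]
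Take $\nu_e=\mu$. In the standard Gaussian case all weights \eqref{eq:weights} equal $1$. In the Poisson case $w(i\to j)=e^{\alpha_i+\beta_j}$ and $w(j\to i)=x_{ij}$, so $\Delta_j$ is the $j$th column sum and $M_{jk}=e^{\beta_k}/\sum_le^{\beta_l}$. In both cases $D_o$ does not depend on $x$. Hence $\hX$ has \emph{exactly} the law $\lambda$, for all margins and all dimensions.
\end{example}

\begin{example}[Sparse margins]\label{ex:sparse}
In the lattice case, suppose that $m\asymp n$ and that all line sums are of order $\rho n$, with $\rho$ below a small constant. We check that the margins are tame at a density of order $\rho$. The typical table exists by \cite[Thm.\ 1.7]{LM}. Let $i_0$ be a row with median $\alpha^*_i$. The column sums force $z_{i_0j}\le C\rho$ for all $j$, so a positive fraction of the $z_{i_0j}$ are at least $c\rho$. The row sums then force $\alpha^*_i\le\alpha^*_{i_0}+C$ for all $i$. Thus $z_e\le C\rho$, so $z_{ij}\asymp e^{\alpha_i^*+\beta_j^*}$. Summing over lines gives $z_{ij}\asymp r_ic_j/\sum_kr_k\asymp\rho$.
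\end{example}

\section{Proof of the exact formula}\label{sec:exact}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:exact}}]
Fix $x<B$ with $p(x)>0$. By \eqref{eq:stein}, $F_{e,\theta}(x)$ is strictly decreasing in $\theta$. It decreases from $1$ to $0$ across the tilt interval. At an infinite endpoint this is clear. At a finite endpoint the normalizing constant diverges, since the interval is open, while the contribution of the opposite half-line stays bounded. So $T_e(x)$ is well defined and strictly increasing in $x$, and $C_e$ is convex.

\emph{Continuous case.} The function $T_e$ maps $(A,B)$ onto the tilt interval. For fixed $\theta\in\Theta$, the function $C_e(x)-\theta x$ is bounded below and grows at an infinite endpoint of $(A,B)$. Subtracting these linear terms does not change the problem, so the cost attains its minimum on the closure of $\T$. At a finite endpoint of $(A,B)$ the slope $T_e$ is infinite. Hence the minimizer lies in $\T$, and it is unique by strict convexity. It is characterized by the Lagrange equations $T_e(x_e)=\alpha_i+\beta_j$, which are \eqref{eq:kkt}.

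It follows that $(x,\alpha,\beta)\mapsto(F_{e,\vartheta_e}(x_e))_e$ is a $C^1$ bijection onto $(0,1)^{mn}$. Its differential is
\[
dU_e=p_{e,\vartheta_e}(x_e)\,\big[dx_e-\tau_{e,\vartheta_e}(x_e)(d\alpha_i+d\beta_j)\big].
\]
Describe the matrix in brackets by its upper left $(m-1)\times(n-1)$ entries and its line sums at the vertices $v\neq o$. This change of coordinates is unimodular, and it makes the differential block triangular because $dx$ has zero margins. One diagonal block is the identity. Up to signs, the other is the reduced Laplacian with edge weights $\tau_{e,\vartheta_e}(x_e)$, whose determinant is $D_o$. This proves \eqref{eq:exact}.

\emph{Lattice case.} The set $\T$ is finite, and it is nonempty by the integrality of flow polytopes. Distinct tables have distinct costs almost surely, since $C_e(k)-C_e(l)$ is strictly monotone in $U_e$ for $k\ne l$.

Fix $x\in\T$. Its residual digraph has an arc $i\to j$ of length $T_e(x_e)$ if $x_e<B$, and an arc $j\to i$ of length $-T_e(x_e-1)$ if $x_e>0$. By the optimality criterion for convex-cost flows, $x$ is optimal if and only if some $u\in\R^N$ is \emph{feasible}, meaning that $u_v-u_{v'}$ is at most the length of $v\to v'$ for every arc. With $\alpha_i=u_i$ and $\beta_j=-u_j$, feasibility is \eqref{eq:kkt}.

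Let $z$ be any real matrix with entries in $(A,B)$ and margins $(\br,\bc)$. Then
\begin{equation}\label{eq:strong}
\text{the arcs }\{i\to j:x_{ij}\le z_{ij}\}\cup\{j\to i:x_{ij}\ge z_{ij}\}\text{ form a strongly connected digraph.}
\end{equation}
Indeed, every edge carries such an arc, and each of these arcs lies on a directed cycle of such arcs because $z-x$ is a circulation. All of these arcs are residual.

When $x$ is optimal, choose $u_v$ to be the distance from $v$ to $o$. Distinct simple paths have distinct lengths almost surely, so there is a unique shortest-path tree directed towards $o$. A given directed tree $\mathcal A$ determines a unique $u$ with $u_o=0$ that has equality on the arcs of $\mathcal A$. Up to a null set, this $u$ is feasible if and only if $x$ is optimal with shortest-path tree $\mathcal A$.

It remains to compute the density of this event in $u$. The variable $T_e(k)$ has density $-\partial_\theta F_{e,\theta}(k)$. At $\theta=\vartheta_e$, this equals $p_{e,\vartheta_e}(x_e)\,w(i\to j)$ for $k=x_e$, and $p_{e,\vartheta_e}(x_e)\,w(j\to i)$ for $k=x_e-1$. In particular, the weights are nonnegative and vanish on non-residual arcs. The arcs of $\mathcal A$ use distinct cells, and their lengths are unimodular coordinates for $u$. Given $u$, each other cell independently satisfies \eqref{eq:kkt} with probability $p_{e,\vartheta_e}(x_e)$. Multiplying these factors and summing over $\mathcal A$ gives \eqref{eq:exact}.
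\end{proof}

\section{Proof of lossless transference}\label{sec:main}

Let $P$ be the joint law of the plan and its potentials. We compare it with a product law $Q$ whose first factor is $\lambda$. The first goal is to show that $|\log(dP/dQ)|$ is typically at most a power of $\log n$. After that, very likely events can be moved between $P$ and $Q$ in both directions. We then show that $\log(dP/dQ)$ is nearly constant, estimating each of its terms under the more convenient law.

\subsection{Notation and estimates for a single cell}

Constants $c,C>0$ depend only on $\mu$ and $\delta$. We write $f\prec g$, or $f=O_\prec(g)$, if $|f|\le(\log n)^Cg$. We may assume that $n$ is large and that $d\ge(\log n)^{C_0}$, where $C_0$ is chosen after all other exponents, since otherwise the theorem is trivial. Set
\[
\Lambda=(\log n)^2,\qquad\eta=\Lambda/\sqrt d,\qquad\eps=C_1\Lambda/n,
\]
where $C_1$ is a large constant. Note that $\eps\le\eta^2$.

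For $a\in\R^N$ and $e=(i,j)$, write $a_e=a_i+a_j$. Independently of $U$, choose the root $o$ to be a random column, with probabilities $q_o\propto V_o$. Let $\widehat a=(\widehat\alpha-\alpha^*,\widehat\beta-\beta^*)$, normalized to lie in the hyperplane $\{\sum_ia_i=\sum_ja_j\}$. Let $\K$ be the set of $a$ in this hyperplane with $\|a\|_\infty\le\eta$. The law $P$ of $(\hX,\widehat a)$ is given by \eqref{eq:exact} with $D:=\sum_oq_oD_o$ in place of $D_o$.

Write $p_e(x,t)$, $\mm_e(t)$ and $w_e(x,t)$ for the density, mean and Stein kernel of $\nu_e$ tilted by $\theta_e+t$. Put $w^-_e(x,t)=w_e(x,t)+\iota(x-\mm_e(t))$.

\begin{lemma}\label{lem:one}
The following hold for all $e$ and all $|t|\le c$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item $\psi''(\theta_e+t)\asymp\rho$, $\E e^{c|Y_e(t)|}\le C$, and $\E|Y_e(t)|^k\le C(k)\rho$ for $k\ge1$. The same moment bounds hold under $p_e(\cdot,t)$.
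\item $\tau_e(x)$ and $|\partial_t^kw_e(x,t)|$ for $k=0,1,2$ are at most $C\rho(1+|x|)$. Moreover, $|w_e(x,0)-\tau_e(x)|\le C\rho\eps(1+|x|)$ and $p_e(x,t)\le e^{C/n}p_{\theta_e+t}(x)$.
\item If $\widehat a_e\ge t+\eps$, then $\hX_e\ge Y_e(t)$. If $\widehat a_e\le t-\eps$, then $\hX_e\le Y_e(t)$. Also, $\mm_e(t)=\psi'(\theta_e+t)+O(\rho\eps)$.
\item In the lattice case, $w_e(x,t)\ge c\rho$ for $x\le z_e$, and $w_e^-(x,t)\ge c$ for $x\ge1$. In the continuous case, $\P(w_e(Y_e,t)<\omega)\le C\sqrt\omega$ for all $\omega>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the continuous case the tilts lie in a compact subset of $\Theta$. In the lattice case $e^{\theta_e}\asymp\rho$, and the tilts lie below a fixed $\theta_0\in\Theta$, so that $p_\theta(0)\ge c$ and $p_\theta(x)\le Ce^{(\theta-\theta_0)x}p_{\theta_0}(x)$. This gives (i) for $\mu$. By \eqref{eq:stein},
\[
e^{\psi(\theta)}\tau_\theta(x)=\frac1{p(x)}\iint_{y\le x<y'}(y'-y)\,e^{\theta(y+y'-x)}\mu(dy)\mu(dy').
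\]
In the lattice case $y+y'-x\ge1$, so $\tau_\theta\le Ce^{\theta-\theta_0}\tau_{\theta_0}$. Thus $\tau_{\theta_e+t}(x)\le C\rho(1+|x|)$ in both cases. The display is the Laplace transform of a positive measure, so its derivatives at $\theta$ are bounded by a constant times the sum of its values at $\theta\pm c$.

With the affine choice, $\nu_e$ is proportional to a tilt of $\mu$ by $O(1/n)$. Otherwise $d\nu_e/d\mu=1+O(\Lambda/n)$. Then tilted densities, tail probabilities and, by \eqref{eq:stein}, Stein kernels change by factors $1+O(\Lambda/n)$. In either case we obtain the rest of (i) and the bounds on $w_e$. The bound on $p_e$ follows from $\kappa_e\ge0$, $\E\kappa_e(Y_e(t))\le C/n$ and Jensen's inequality.

For $W\sim\mu_\theta$ we have
\begin{equation}\label{eq:odds}
\partial_\theta\log\frac{1-F_\theta(x)}{F_\theta(x)}=\E[W\mid W>x]-\E[W\mid W\le x]\ge c .
\end{equation}
The inequality is clear on the lattice, and follows from $p_\theta\le C$ in the continuous case. Therefore $F_{e,\theta_e+t+\eps}\le F_{\theta_e+t}\le F_{e,\theta_e+t-\eps}$ if $C_1$ is large, with strict inequalities where $0<F_{\theta_e+t}<1$. Together with \eqref{eq:kkt}, this gives (iii).

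Let $F=F_{e,\theta_e+t}$. In the lattice case, keeping only the terms with $y=x$ in \eqref{eq:stein} gives $w_e(x,t)\ge1-F(x)$. This is at least $c\rho$ for $x=0$. It is at least $c$ for $1\le x\le z_e$, since $\theta_e$ then lies in a compact set. Similarly, $w_e^-(x,t)=-\partial_tF(x-1)/p_e(x,t)\ge F(x-1)\ge c$ for $x\ge1$. In the continuous case, \eqref{eq:odds} for $\nu_e$ gives $w_e\ge cF(1-F)$. So $\{w_e<\omega\}$ has probability $O(\omega)$ under $p_e(\cdot,t)$, and the Cauchy--Schwarz inequality gives the bound for $Y_e$.
\end{proof}

Let $b_v$ be the prescribed sum of the line $v$. By (i) and Chernoff's bound, for $1\le L\le d$,
\begin{equation}\label{eq:lines}
\P\Big(\Big|\sum_{e\ni v}Y_e(t)-b_v\Big|>C\big(d|t|+\sqrt{dL}\,\big)\Big)\le2e^{-L}.
\end{equation}

\subsection{Localization of the potentials}

\begin{lemma}\label{lem:loc}
If $\widehat a\in\K$, then $Y(-3\eta)\le\hX\le Y(3\eta)$. With probability at least $1-1/n$, we have $\widehat a\in\K$ and $\max_e|\hX_e|\le C\log n$.
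\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{lem:one}(iii). With Lemma \ref{lem:one}(i), it also gives the bound on the entries once we know that $\widehat a\in\K$.

Let $\eta_0=C_2\sqrt{(\log n)/d}$ and $G_e^\pm=\min\{1,|Y_e(\pm\eta_0)-Y_e|\}$. Let $I=[0,1]$ in the lattice case, and let $I$ be a fixed compact subinterval of $(A,B)$ of length at most one otherwise. Then
\[
\E G_e^\pm\ge\int_I|F_{\theta_e}(x)-F_{\theta_e\pm\eta_0}(x)|\,dx\ge c\rho\eta_0.
\]
Consider vertex sets $S\subseteq S'$ with $1\le|S|\le N/2$ and $|S'|\le(1+c_0)|S|$. At least $\min(m,n)|S|/2$ edges leave $S$. So if $c_0$ is small, at least $cn|S|$ edges join $S$ to the complement of $S'$. Sum $G_e^+$ over those with their row in $S$, and $G_e^-$ over those with their column in $S$. By Chernoff's bound the total is at least $cd\eta_0|S|$, except with probability $e^{-cd\eta_0|S|}$. There are at most $(N+1)^{2k}$ pairs with $|S|=k$. Hence, with probability $1-O(n^{-2})$, this lower bound holds for all pairs, and by \eqref{eq:lines} the line sums of $Y$ and $Y(\pm\eps)$ are $b_v+O(\sqrt{d\log n})$. We work on this event.

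Put $u_i=\widehat a_i$ for rows and $u_j=-\widehat a_j$ for columns. Let $S=\{u\ge t\}$ and $S'=\{u\ge t-2\eta_0\}$, and suppose that they form a pair as above. Adding the row sums of $\hX-Y$ over $S$ and subtracting its column sums over $S$ gives
\[
\sum_{i\in S,\,j\notin S}(\hX-Y)_{ij}+\sum_{i\notin S,\,j\in S}(Y-\hX)_{ij}\le C|S|\sqrt{d\log n}.
\]
By Lemma \ref{lem:one}(iii), each term is at least $Y_e(-\eps)-Y_e(\eps)$, and it is at least the corresponding $G_e^\pm$ if $e$ leaves $S'$. So the left side is at least $(cC_2-C)|S|\sqrt{d\log n}$. This is a contradiction if $C_2$ is large.

Thus a nonempty level set with at most $N/2$ vertices grows by a factor $1+c_0$ whenever the level drops by $2\eta_0$. More than half of the vertices therefore have $u_v\ge\max u-C\eta_0\log n$. Symmetrically, more than half have $u_v\le\min u+C\eta_0\log n$. Since $\sum_vu_v=0$, we conclude that $\|u\|_\infty\le C\eta_0\log n\le\eta$.
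\end{proof}

\subsection{A crude transference principle}

Call a set of tables \emph{negligible} if its $\lambda$-measure is at most $e^{-cn\Lambda}$. A union of $n^{O(n)}$ such sets is negligible. For a family $f=(f_e)$ of functions, put
\[
S_v[f](x)=\sum_{e\ni v}\big(f_e(x_e)-\E f_e(Y_e)\big),\qquad S[f](x)=\sum_e\big(f_e(x_e)-\E f_e(Y_e)\big).
\]
If $|f_e|\le s$ for all $e$, then
\begin{equation}\label{eq:triv}
\Var f_e(Y_e)\le C\rho s^2,\qquad|S_v[f](x)|\le Csd\quad\text{for all }x\in\T.
\end{equation}
This is obvious when $\rho=1$. In the lattice case it holds because $\P(Y_e\neq0)\le C\rho$ and each line of $x$ has at most $Cd$ nonzero entries.

Fix $c_1>0$ so small that $|x|\le c_1\Lambda$ implies $w_e(x,t)\le\rho\Lambda$ and $\kappa_e(x)=h_e\tau_e(x)$. Call an entry \emph{large} if $|x_e|>c_1\Lambda$.

\begin{lemma}\label{lem:crude}
Fix $a\in\K$ and functions with $|f_e|\le s$. Outside a negligible set:
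\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item $S[f]\prec sn\sqrt d$ and $\sum_vS_v[f]^2\prec s^2nd$.
\item The absolute values of the large entries sum to $O_\prec(n)$.
\item Some column $o$ can be reached from every vertex by a directed path of $O_\prec(1)$ arcs, each of which has weight at least $e^{-\Lambda}$ at $(x,a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Xi=\int_\T\prod_ep_{\theta_e}(x_e)\,dx$. On the event of Lemma \ref{lem:loc} we have $D\le n^{Cn}$. By Lemma \ref{lem:one}(ii) and the maximum likelihood property, $\prod_ep_e(x_e,a_e)\le e^{Cn}\prod_ep_{\theta_e}(x_e)$. Integrating \eqref{eq:exact} over that event gives $\Xi\ge n^{-Cn}$.

The entries outside a spanning tree are unimodular coordinates on $\T$, and $p_{\theta_e}\le C$. So for any spanning tree,
\begin{equation}\label{eq:crude}
\text{the off-tree entries of $X$ have density at most $n^{Cn}$ relative to those of $Y$.}
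\end{equation}

(i) Apply Bernstein's inequality off a tree, with failure probability $e^{-n\Lambda}$, and bound the tree terms by $2Ns$. Outside a negligible set, this gives $S[f]\prec(n\sum_e\Var f_e(Y_e))^{1/2}+ns$. The first claim follows from \eqref{eq:triv}.

Apply the same estimate to every signed sum of $k$ rows, for every $k$. It shows that the $k$th largest $|S_i[f]|$ is $O_\prec(s\sqrt{nd/k}+sn/k)$. By \eqref{eq:triv} and $\min(d,n/k)\le\sqrt{nd/k}$, it is in fact $O_\prec(s\sqrt{nd/k})$. Sum the squares, and treat the columns in the same way.

(ii) We have $\E\exp(c|Y_e|\mathbf 1\{|Y_e|>c_1\Lambda\})\le1+n^{-10}$. Use Markov's inequality and \eqref{eq:crude} for two edge-disjoint spanning trees.

(iii) Call an arc \emph{strong} if its weight is at least $e^{-\Lambda}$. In the continuous case, use \eqref{eq:crude} for a spanning tree of bounded degree, together with Lemma \ref{lem:one}(iv). Outside a negligible set, at least three quarters of the cells of every line give strong arcs in both directions. Then paths of length at most three suffice.

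In the lattice case, $i\to j$ is strong if $x_{ij}=0$, and $j\to i$ is strong if $x_{ij}\ge1$. Apply (i) to $f_e=\mathbf 1_{\{0\}}$. It shows that all but $O_\prec(1)$ lines contain at least $cn$ zeros; call such lines \emph{typical}. By \eqref{eq:crude}, the tables that have a zero $cn\times cn$ submatrix form a negligible set. So any typical row reaches a fixed typical column $o$ along three strong arcs. All arcs in \eqref{eq:strong} are strong when $z=Z$, so every vertex has a strong path to a typical row. A shortest such path passes only through atypical rows before it ends, and hence has length $O_\prec(1)$.
\end{proof}

\subsection{Two-way transference at quasi-polynomial cost}

Let $\bar\Delta_v(a)$ be the expectation of $\Delta_v$ when $x$ is replaced by $Y$. By Lemma \ref{lem:one}, $\bar\Delta_v(a)=V_v(1+O(\eta))\asymp d$ on $\K$. A table $x\in\T$ has the same margins as $\E Y$, so for rows and columns alike,
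\begin{equation}\label{eq:y}
\Delta_v=\bar\Delta_v(1+y_v),\qquad y_v:=S_v[w]/\bar\Delta_v,\qquad\text{where }w_e=w_e(\cdot,a_e).
\end{equation}
Let $\pi$ be the probability measure on $\K$ with density proportional to
\begin{equation}\label{eq:pi}
\exp\Big(\sum_e\int_0^{a_e}(z_e-\mm_e(t))\,dt\Big)\prod_v\bar\Delta_v(a),
\end{equation}
and let $Q=\lambda\otimes\pi$. On $\T$, the product $\prod_ep_e(x_e,a_e)$ is proportional to $\prod_ep(x_e)e^{-\kappa_e(x_e)}$ times the exponential in \eqref{eq:pi}. So by Theorem \ref{thm:exact} there is a number $\Gamma>0$ such that, on $\T\times\K$,
\begin{equation}\label{eq:Phi}
\frac{dP}{dQ}=\Gamma e^{\Phi},\qquad\Phi(x,a):=\log D-\sum_v\log\bar\Delta_v-S[\kappa].
\end{equation}

\begin{lemma}\label{lem:det}
There is $L_0\prec1$ with the following property. For each $a\in\K$ and all $x$ outside a negligible set, $\Phi\ge-L_0$. If in addition $x$ has no large entry, then $\Phi\le L_0$.
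\end{lemma}

\begin{proof}
Truncate the weights by setting $\widetilde w_e=\min(w_e,\rho\Lambda)$ and $\widetilde w_e^-=\widetilde w_e+\iota(x_e-\mm_e(a_e))$. They remain nonnegative, and strong arcs remain strong. The truncation can only decrease $D$, and it changes nothing if no entry is large. Write the new out-degrees as $\widetilde\Delta_v=\bar\Delta_v(1+\widetilde y_v)$, so that $\widetilde y_v=S_v[\widetilde w]/\bar\Delta_v+O(n^{-5})$. We claim that, outside a negligible set,
\begin{equation}\label{eq:ytilde}
\sum_v\widetilde y_v^{\,2}\prec1,\qquad\sum_v\widetilde y_v-S[\kappa]\prec1.
\end{equation}
The first bound is Lemma \ref{lem:crude}(i) with $s=\rho\Lambda$. The second expression equals $S[f]+O(n^{-4})$, where $f_e=(\bar\Delta_i^{-1}+\bar\Delta_j^{-1})\widetilde w_e-\kappa_e$. By the choice of $\kappa_e$, we have $f_e(x)\prec\eta/n$ for $|x|\le c_1\Lambda$. For other $x$ we have $|f_e(x)|\le C|x|/n$. Parts (i) and (ii) of Lemma \ref{lem:crude} bound these two contributions.

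The upper bound on $\Phi$ now follows from $D_o\le\prod_{v\ne o}\Delta_v$, $\log(1+y)\le y$ and $\widetilde y_o\ge-1$.

For the lower bound, call $v$ \emph{bad} if $\widetilde y_v<-1/2$. There are $O_\prec(1)$ bad vertices. Take $o$ from Lemma \ref{lem:crude}(iii). Every $v\ne o$ has $\widetilde\Delta_v\ge e^{-\Lambda}$, and $\log(1+y)\ge y-y^2$ for $y\ge-1/2$. Hence
\[
\sum_{v\ne o}\log\widetilde\Delta_v\ge\sum_v\log\bar\Delta_v+S[\kappa]-O_\prec(1).
\]
Since $q_o\ge c/n$, by \eqref{eq:schur} it remains to show that $-\log\det(I-W)\prec1$, where $W$ is the matrix $M^{(o)}$ for the truncated weights.

In the sum defining $W$, the rows $i$ that are not bad together contribute $O_\prec(1/n)$ to each entry. A bad row $i$ contributes a nonnegative matrix whose entries sum to at most $\sum_j\widetilde w^-_{ij}/\widetilde\Delta_j$. This sum is $O_\prec(1)$, because each bad column adds at most $1$, the other columns have $\widetilde\Delta_j\ge cd$, and $\sum_j\widetilde w_{ij}^-\prec d$. Therefore $\tr W+\|W\|_{HS}^2\prec1$.

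By Lemma \ref{lem:crude}(iii), the walk with these weights hits $o$ within $O_\prec(1)$ steps with probability at least $e^{-O_\prec(1)}$, from any starting vertex. So the spectral radius $r$ of $W$ satisfies $1-r\ge e^{-O_\prec(1)}$. Schur's inequality gives $\tr W^k\le r^{k-2}\|W\|_{HS}^2$ for $k\ge2$. Thus
\[
-\log\det(I-W)=\sum_{k\ge1}\frac{\tr W^k}k\le\tr W+\|W\|_{HS}^2\Big(1+\log\frac1{1-r}\Big)\prec1.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:two}
There is $L$ with $\Lambda\le L\prec1$ such that the following holds. If $\mathcal E\subseteq\T\times\K$ has probability at most $e^{-L}$ under one of $P$ and $Q$, then it has probability $O(1/n)$ under both.
\end{prop}

\begin{proof}
By Lemma \ref{lem:det}, $Q(\Phi<-L_0)\le1/n$. Since $P$ has total mass one, $\Gamma\le2e^{L_0}$. If no entry is large, then $\Phi\le Cn\log n$. So the event that $a\in\K$, no entry is large and $\Phi>L_0$ has $P$-probability at most $\Gamma n^{Cn}e^{-cn\Lambda}$. Together with Lemma \ref{lem:loc}, this gives $P(a\in\K,\ \Phi\le L_0)\ge1-2/n$. In particular, $\Gamma\ge e^{-L_0}/2$.

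Thus $dP/dQ\ge e^{-2L_0}/2$ outside a set of $Q$-probability $1/n$, and $dP/dQ\le2e^{2L_0}$ outside a set of $P$-probability $2/n$. Take $L=2L_0+\Lambda$.
\end{proof}

\subsection{Concentration of the likelihood ratio}

Say that a property of $(x,a)\in\T\times\K$ is \emph{likely} under $P$, or under $Q$, if the set where it fails has probability at most $e^{-L}$ under that law.

Choose an integer $R$ with $\Lambda\le R\prec1$ such that $\max_e|Y_e(\pm3\eta)|\le R$, except with probability $e^{-2L}$. From now on, the argument of every function of a single entry is clipped to $[-R,R]$. This does not change values on tables with $\max_e|x_e|\le R$. It changes expectations by $O(n^{-10})$, which we absorb into the error terms. After clipping, $\tau_e$ has supremum and Lipschitz constant $O_\prec(\rho)$.

Define a vector $\xi=\xi(x)$ and a linear map $\mathcal B$ by
\[
\xi_v=\frac{S_v[\tau]}{V_v},\qquad(\mathcal Ba)_v=\frac1{V_v}\sum_{e\ni v}\chi_ea_e,\qquad\chi_e=\Cov(\tau_e(Y_e),Y_e)\prec\rho^2.
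\]
The matrix $\mathcal B$ has absolute row and column sums $O_\prec(\rho)$. We write $\|\cdot\|$ for the Euclidean norm, and ``const'' for a number that does not depend on $(x,a)$.

\begin{lemma}\label{lem:P}
Each of the following is likely under $P$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item $\max_e|x_e|\le R$ and $S[\kappa]-S[h\tau]\prec1/n$.
\item $\xi_v$ and $y_v$ are $O_\prec(\rho d^{-1/2})$ for all $v$.
\item $\log\sum_o\det(I-M^{(o)})=\mathrm{const}+O_\prec(d^{-1/2})$, where $o$ ranges over the columns.
\item $\|\xi-\mathcal Ba\|^2=\mathrm{const}+O_\prec(d^{-1/4})$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work on the event $\widehat a\in\K$, and discard polynomially many events of probability $O(e^{-2L})$. By Lemma \ref{lem:loc} and \eqref{eq:lines}, for every $v$,
\begin{equation}\label{eq:close}
\sum_{e\ni v}|\hX_e-Y_e|\le\sum_{e\ni v}\big(Y_e(3\eta)-Y_e(-3\eta)\big)\prec\sqrt d .
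\end{equation}

(i) The expected number of large entries of $Y(\pm3\eta)$ is $o(1)$, and the cells are independent. So $\hX$ has at most $2L$ large entries. Only these have $\kappa_e\ne h_e\tau_e$, and each contributes $O_\prec(1/n)$.

(ii) Bernstein's inequality gives $S_v[\tau](Y)\prec\rho\sqrt d$, and \eqref{eq:close} transfers this bound to $\hX$. Since $w_e-\tau_e\prec\rho\eta$, \eqref{eq:triv} gives $S_v[w-\tau]\prec\rho\sqrt d$ as well. In particular, $\Delta_v=V_v(1+O_\prec(d^{-1/2}))$.

(iii) Let $\tau_e^-(x)=\tau_e(x)+\iota(x-z_e)$ and
\[
\bar M_{jk}=\sum_i\frac{\E[\tau^-_{ij}(Y_{ij})\tau_{ik}(Y_{ik})]}{V_jV_i}.
\]
At $(\hX,\widehat a)$ we have $w_e-\tau_e(Y_e)\prec\rho\eta+\rho|\hX_e-Y_e|$ and $w_e^--\tau^-_e(Y_e)\prec\rho\eta+|\hX_e-Y_e|$. Also $w_e\prec\rho$, $\tau_e^-(Y_e)\prec1$ and $\sum_i\tau^-_{ij}(Y_{ij})\prec d$. By \eqref{eq:close}, the sum $\sum_iw^-_{ij}w_{ik}/V_i$ is therefore within $O_\prec(\rho d^{-1/2})$ of $\sum_i\tau^-_{ij}(Y_{ij})\tau_{ik}(Y_{ik})/V_i$. By Bernstein's inequality, the latter is within $O_\prec(\rho d^{-1/2})$ of its mean. Together with (ii), this shows that the entries of $M-\bar M$ are $O_\prec(n^{-1}d^{-1/2})$.

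The matrix $M^\circ_{jk}=\sum_i\sigma_{ij}^2\sigma_{ik}^2/(V_jV_i)$ is stochastic, with entries of order $1/n$. It therefore contracts the oscillation of a vector by a factor $1-c$. Hence $I-M^\circ+J/n$, where $J$ is the all-ones matrix, has a bounded inverse on $\ell^\infty$. The same holds for $\bar M$, which differs from $M^\circ$ by a diagonal matrix with entries $O(1/n)$. So $(I-\bar M+J/n)^{-1}(M-\bar M)$ has entries $O_\prec(n^{-1}d^{-1/2})$, and
\[
\det(I-M+J/n)=\det(I-\bar M+J/n)\,\big(1+O_\prec(d^{-1/2})\big).
\]
The left side equals $\sum_o\det(I-M^{(o)})$. Indeed, $M$ is stochastic, so both are the product of the eigenvalues of $I-M$ with one zero omitted.

(iv) Fix $a'\in(n^{-1}\Z)^N$ with $\|a'\|_\infty\le\eta$, and signs $s\in\{\pm1\}^N$. The variables
\[
\tau_e(Y_e(a'_e))-\tau_e(Y_e)-\chi_ea'_e
\]
are independent and $O_\prec(\rho)$. Their means are $O_\prec(\rho^2\eta^2)$ by Taylor's theorem. Their variances are $O_\prec(\rho^3\eta)$, because $\E|Y_e(a'_e)-Y_e|\le C\rho\eta$. By Bernstein's inequality, their sum with coefficients $s_i+s_j$ is $O_\prec(\rho nd^{1/4})$, except with probability $e^{-n\Lambda}$. With the same failure probability, the clipped quantiles satisfy $\sum_e(Y_e(a_e'+2\eps)-Y_e(a_e'-2\eps))\prec n$. Take a union bound over the $n^{O(n)}$ choices of $(a',s)$.

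Now let $a'$ be $\widehat a$ rounded towards zero. By Lemma \ref{lem:one}(iii), $\hX_e$ lies between $Y_e(a'_e-2\eps)$ and $Y_e(a'_e+2\eps)$. Maximizing over $s$ and dividing by $V_v\asymp d$, we obtain
\[
\|\xi(\hX)-\mathcal B\widehat a-\xi(Y)\|_1\prec d^{1/4}.
\]
All three vectors have entries $O_\prec(d^{-1/2})$. Hence $\|\xi(\hX)-\mathcal B\widehat a\|^2=\|\xi(Y)\|^2+O_\prec(d^{-1/4})$. Finally, the terms $\xi_i(Y)^2$ are independent over the rows $i$, and by the proof of (ii) they may be truncated at level $O_\prec(1/n)$. The same is true over the columns. Hoeffding's inequality gives $\|\xi(Y)\|^2=\mathrm{const}+O_\prec(n^{-1/2})$.
\end{proof}

Under $Q$ the table and the potentials are independent. This controls the terms in which they interact.

\begin{lemma}\label{lem:Q}
Each of the following is likely under $Q$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item $\|\xi\|\prec1$ and $\|y-\xi\|\prec d^{-1/2}$.
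\item $\sum_vy_v-S[h\tau]\prec d^{-1/4}$.
\item $\|\xi-\mathcal Ba\|^2=\|\xi\|^2+\mathrm{const}+O_\prec(d^{-1/4})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), fix $a$ and apply Lemma \ref{lem:crude}(i) to $\tau$ and to $w-\tau$, which are $O_\prec(\rho)$ and $O_\prec(\rho\eta)$ respectively.

For the other parts we need concentration under $\pi$. Let $\gamma$ be the Gaussian measure on the hyperplane $\{\sum_ia_i=\sum_ja_j\}$ with density proportional to $\exp(-\frac12\sum_e\sigma_e^2a_e^2)$. On this hyperplane $\sum_ea_e^2\ge\min(m,n)\|a\|^2$. So the covariance of $\gamma$ has norm $O(1/d)$, and $\gamma(\K)\ge1/2$. By Lemma \ref{lem:one}, the logarithm of \eqref{eq:pi} is
\[
\mathrm{const}-\tfrac12\sum_e\sigma_e^2a_e^2+O\big(n^2\rho(\eta^3+\eps\eta)+n\eta\big).
\]
Hence $d\pi/d\gamma\le\exp(O_\prec(n/\sqrt d))$. If $g$ has Lipschitz constant $O_\prec(\sqrt\rho)$, then Gaussian concentration gives $\gamma(|g-\E_\gamma g|>t)\le2\exp(-nt^2/(\log n)^C)$. Since $n/\sqrt d\ge L$, it follows that
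\begin{equation}\label{eq:gauss}
g(a)-\E_\gamma g\prec d^{-1/4}\quad\text{except with $\pi$-probability }e^{-2L}.
\end{equation}

(ii) By Taylor's theorem, $1/\bar\Delta_v(a)=1/V_v+(Ha)_v/d+O(\eta^2/d)$, where $H$ is a deterministic matrix with bounded absolute row and column sums. Therefore
\[
(\bar\Delta_i^{-1}+\bar\Delta_j^{-1})\,w_e(x,a_e)=h_e\tau_e(x)+a_eh_e\partial_tw_e(x,0)+(Ha)_e\tau_e(x)/d+f_e(x),
\]
with a remainder $f_e\prec\eta^2/n$. Applying $S[\cdot]$ gives
\[
\sum_vy_v-S[h\tau]=\sum_va_vS_v[h\,\partial_tw(\cdot,0)]+\sum_v(Ha)_vS_v[\tau/d]+S[f].
\]
For fixed $a$, Lemma \ref{lem:crude}(i) gives $S[f]\prec d^{-1/2}$. The two sums on the right form a linear function of $a$ whose coefficients depend only on $x$. The functions $h_e\partial_tw_e$ and $\tau_e/d$ are $O_\prec(1/n)$. So by Lemma \ref{lem:crude}(i), the coefficient vector has norm $O_\prec(\sqrt\rho)$ outside a negligible set. Now fix $x$ and apply \eqref{eq:gauss}.

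(iii) Fix $x$ with $\|\xi\|\prec1$, and apply \eqref{eq:gauss} to $g(a)=\|\xi-\mathcal Ba\|$. We have $\E_\gamma g^2=\|\xi\|^2+\E_\gamma\|\mathcal Ba\|^2$, and the last term is a constant of size $O_\prec(n\rho^2/d)=O_\prec(1)$. Also $\Var_\gamma g\prec1/d$. The claim follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
Let $\mathcal G\subseteq\T\times\K$ be the set where all seven conclusions of Lemmas \ref{lem:P} and \ref{lem:Q} hold. By Lemma \ref{lem:loc} and Proposition \ref{prop:two}, both $P(\mathcal G)$ and $Q(\mathcal G)$ are $1-O(1/n)$.

On $\mathcal G$ we have $q_o/\Delta_o=(\sum_jV_j)^{-1}(1+O_\prec(d^{-1/2}))$ for every column $o$. So \eqref{eq:schur}, \eqref{eq:y} and Lemma \ref{lem:P}(iii) give
\[
\Phi=\mathrm{const}+\sum_v\log(1+y_v)-S[\kappa]+O_\prec(d^{-1/2}).
\]
Expand the logarithm.
\begin{itemize}[leftmargin=2em]
\item The linear term cancels $S[\kappa]$ up to $O_\prec(d^{-1/4})$, by Lemmas \ref{lem:P}(i) and \ref{lem:Q}(ii).
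\item The quadratic term is $-\frac12\|\xi\|^2+O_\prec(d^{-1/2})$, by Lemma \ref{lem:Q}(i). Comparing Lemma \ref{lem:P}(iv) with Lemma \ref{lem:Q}(iii) shows that $\|\xi\|^2=\mathrm{const}+O_\prec(d^{-1/4})$.
\item The remainder is $O(\|y\|_\infty\|y\|^2)=O_\prec(d^{-1/2})$.
\end{itemize}
By \eqref{eq:Phi}, $dP/dQ$ is constant on $\mathcal G$ up to a factor $1+O_\prec(d^{-1/4})$. Since $\mathcal G$ has probability $1-O(1/n)$ under both laws, $d_{TV}(P,Q)\prec d^{-1/4}$. The first marginals of $P$ and $Q$ are the laws of $\hX$ and $X$.
\end{proof}

\section{Proof of applications}\label{sec:app}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:sand}}]
By Theorem \ref{thm:main}, we can couple $X$ with $U$ so that $X=\hX$ with probability at least $1-\epsilon_n$. Now apply Lemma \ref{lem:loc}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:max}}]
Let $q_e^\pm=\P(Y_e(\pm3\eta)>s)$. The two tilted densities have ratio $1+O(\eta\log n)$ on $|x|\le C\log n$, and mass at most $n^{-10}$ elsewhere. So $q_e^+-q_e^-\le C\eta(\log n)q_e^-+n^{-10}$. Hence
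\[
0\le\prod_e(1-q_e^-)-\prod_e(1-q_e^+)\le\sum_e(q_e^+-q_e^-)\prod_{e'\ne e}(1-q_{e'}^-)\le C\eta\log n,
\]
because $\sum_eq_e^-\prod_{e'\ne e}(1-q_{e'}^-)$ is a probability. The number $\P(\max_eY_e\le s)$ lies between the two products. By Corollary \ref{cor:sand}, so does $\P(\max_eX_e\le s)$, up to an error $\epsilon_n$. The last claim follows from Lemma \ref{lem:one}(i).
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:esd}}]
With the required probability, $X=\hX$, all entries of $X$ and $Y$ are $O_\prec(1)$, and \eqref{eq:close} holds. Then $\|X-Y\|_{HS}^2\prec n\sqrt d$. By the Hoffman--Wielandt inequality for singular values, the squared Wasserstein distance is at most $\|X-Y\|^2_{HS}/(d\min(m,n))\prec d^{-1/2}$.
\end{proof}

\section{Concluding remarks}\label{sec:end}

\noindent\textbf{The rate.} We have not tried to optimize the exponent $1/4$. It enters through Lemma \ref{lem:P}(iv) and \eqref{eq:gauss}.

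\smallskip\noindent\textbf{Margins that are not tame.} Theorem \ref{thm:exact} holds for these margins, but Theorem \ref{thm:main} does not cover them. When one cell carries a positive fraction of the variance of its row and column, its effect on $D_o$ is no longer a small perturbation.

\smallskip\noindent\textbf{Finer spectral statistics.} The circular law conjecture \cite[Conj.\ 2.3]{LM} is not proved here. Under Assumption \ref{ass}, Theorem \ref{thm:main} reduces it, and any question on local eigenvalue statistics, to the same question for $\hX$.

\smallskip\noindent\textbf{Other constraints.} In the continuous case, the proof of Theorem \ref{thm:exact} applies to any linear constraints, with $D_o$ replaced by the corresponding weighted Gram determinant. In the lattice case it uses the integrality of flows. Symmetric integer matrices and integer tensors will therefore need a new idea.

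\end{document}
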